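\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\bx}{\mathbf x}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\sa}{\mathsf a}
\newcommand{\se}{\mathsf e}
\newcommand{\sm}{\mathsf m}
\newcommand{\sn}{\mathsf n}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\title{\bf Finite time blow-up from smooth data for\\ incompressible fluids with odd viscosity\\ and for planar ideal magnetohydrodynamics}
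\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\subsubsection*{Abstract}
{\footnotesize
The equations of planar non-homogeneous incompressible fluids with odd viscosity are locally well-posed in Sobolev spaces. We prove that they are not globally well-posed: there are $C^\infty$ data of finite energy, with density arbitrarily close to a constant, whose solution becomes singular in finite time. There is no force, no boundary and no vacuum. The same proof gives finite time blow-up from smooth data for the two-dimensional ideal incompressible MHD equations.

The solution consists of infinitely many generations with disjoint supports. The vorticity of each one is spread over many scales, and is arranged to produce a prescribed oscillating strain at the origin. This strain amplifies a tiny Alfv\'en wave, which becomes the vorticity of the next, faster, generation.
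}

\paragraph*{\small 2020 Mathematics Subject Classification:}{\footnotesize 35Q35 (primary); 35B44, 76B03, 76W05 (secondary).}

\paragraph*{\small Keywords:}{\footnotesize odd viscosity; density variations; ideal MHD; finite time blow-up; parametric amplification.}

\section{Introduction}

This paper answers, in the negative, the question of global regularity for incompressible fluids with variable density and odd viscosity. We first recall where the model comes from.

\subsection{Odd viscosity and magnetic tension}

When parity and time reversal are broken at the microscopic level, the viscosity tensor of a fluid may have a skew-symmetric part, which dissipates no energy. In two dimensions this is compatible with isotropy \cite{Av}. If the fluid is incompressible and homogeneous, the resulting force is a gradient, and one is left with the globally well-posed planar Euler equations. If the density varies, its level lines behave like elastic strings, just as magnetic field lines do in a perfect conductor. They carry waves, and they can create vorticity.

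\subsection{Previous studies}

Fanelli, Granero-Belinch\'on and Scrobogna \cite{FGS} proved local well-posedness in $H^s$, $s>2$, together with continuation criteria. Fanelli and Vasseur \cite{FV} treated the full odd stress tensor, found an Els\"asser formulation like that of ideal MHD, and showed that the lifespan tends to infinity with vanishing density variations. General viscosity laws are considered in \cite{Pa}, and weak solutions in the presence of shear viscosity in \cite{Zi}.

For planar ideal MHD one has a continuation criterion \cite{CKS}, global solutions near a non-zero constant field \cite{BSS}, and long lifespans for weak fields \cite{CF}. Blow-up is known for a one-dimensional model \cite{DY}. We know of no earlier example, for either system, of an unforced singularity arising from smooth data of finite energy.

The idea of building a singularity from infinitely many layers, each amplified by the previous ones, is due to C\'ordoba, Mart\'inez-Zoroa and their collaborators \cite{CMZ,CM}. For planar non-homogeneous Euler flows it gives blow-up with a force of class $C^{1,\alpha}$ \cite{CLM}. It has recently led to unforced singularities from smooth data for the three-dimensional Euler equations (announced in \cite{OA}; see also \cite{Zh,ABC}) and for the porous media equation \cite{Da,Zh2}. We follow this general principle, with a different amplification mechanism and a different way of obtaining an exact solution.

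\subsection{The mathematical models and main results}

The system of \cite{FGS}, posed on $\R^2$ with $\nu_0\neq0$, is
\begin{equation}\label{odd}
\begin{cases}
\p_t\rho+\nabla\cdot(\rho u)=0,\qquad \nabla\cdot u=0,\\
\p_t(\rho u)+\nabla\cdot(\rho u\otimes u)+\nabla\pi+\nu_0\nabla\cdot(\rho\nabla u^\perp)=0.
\end{cases}
\end{equation}
In the full model, $\nabla u^\perp$ is replaced by $\nabla u^\perp+\nabla^\perp u$; this amounts to doubling $\nu_0$ and changing $\pi$ \cite{FV}. We use \cite[Theorem 1.1]{FGS} in the following form. If $s>2$, $\inf\rho_0>0$ and $(\rho_0-1,u_0)\in H^{s+1}\times H^s$, there is a unique local solution in this class. It continues beyond a finite time $T$ if $\nabla u$, $\nabla\rho$, $\Delta\rho$ and $\nabla(\pi-\nu_0\rho\curl u)$ are bounded on $[0,T)\times\R^2$.

\begin{theorem}\label{t:odd}
Let $\nu_0\ne0$, $k\in\mathbb N$ and $\varepsilon\in(0,1)$. There exist $\rho_0\in1+C_c^\infty(\R^2)$ with $\|\rho_0-1\|_{C^k}\le\varepsilon$, a divergence-free $u_0\in H^\infty(\R^2)$ with compactly supported vorticity, and $T\in(0,1]$, with the following properties. The solution of \eqref{odd} satisfies $(\rho-1,u)\in C([0,T);H^\infty)$, the fields $u$ and $\nabla\rho$ are bounded on $[0,T)\times\R^2$, and
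\[
\limsup_{t\to T}|\nabla u(t,0)|=\limsup_{t\to T}\|\curl u(t)\|_{L^\infty}=\limsup_{t\to T}\|\Delta\rho(t)\|_{L^\infty}=+\infty .
\]
The same holds for the full model.
\end{theorem}

The second result concerns the ideal MHD system on $\R^2$,
\begin{equation}\label{mhd}
\p_tV+V\cdot\nabla V+\nabla\Pi=B\cdot\nabla B,\qquad \p_tB+V\cdot\nabla B=B\cdot\nabla V,\qquad\nabla\cdot V=\nabla\cdot B=0 .
\end{equation}
Its $H^s$ solutions, $s>2$, exist as long as $\nabla V$ and $\nabla B$ stay bounded.

\begin{theorem}\label{t:mhd}
Let $k\in\mathbb N$ and $\varepsilon>0$. There exist divergence-free $V_0\in H^\infty(\R^2)$ and $B_0\in C_c^\infty(\R^2)$, with $\|B_0\|_{C^k}\le\varepsilon$, and $T\in(0,1]$, such that the solution of \eqref{mhd} belongs to $C([0,T);H^\infty)$, is bounded on $[0,T)\times\R^2$, and satisfies
\[
\limsup_{t\to T}|\nabla V(t,0)|=\limsup_{t\to T}\|\curl V(t)\|_{L^\infty}=\limsup_{t\to T}\|\curl B(t)\|_{L^\infty}=+\infty .
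\]
\end{theorem}

\begin{rem}
The initial velocity depends on $\varepsilon$, so there is no conflict with the lifespan bounds of \cite{FV,CF}. We make no claim about the stability of the singularity.
\end{rem}

\subsection{Strategy of the proof}

Both systems are cases of \eqref{M} below, so we use the language of MHD. Each generation goes through two stages.

\paragraph*{Amplification.} A generation starts as a weak magnetic sheet carrying a much weaker wave. The earlier generations produce an almost linear flow near the origin, which compresses and expands the sheet $J$ times. Each cycle multiplies the vorticity of the wave by roughly $\ell^{-1/6}$, where $\ell$ is the final length scale. The initial wave can thus be smaller than any given power of $\ell$, and this is why the data are smooth. The final vorticity can be prescribed. This is a strongly modulated form of the parametric instability of Alfv\'en waves in linear flows \cite{Cr,LZ}.

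\paragraph*{Production of strain.} The amplified vorticity then evolves essentially by the Euler equations. It is odd in both variables and occupies about $N$ dyadic scales, so its strain exceeds its size by a factor $N$, as in \cite{BC,BL,EJ}. In logarithmic coordinates the dynamics reduces to a transport model, by the decomposition of the Biot--Savart law of \cite{KS}; compare \cite{El}. We solve an inverse problem for this model, so that the strain at the origin performs the cycles needed by the next generation. A barrier keeps the magnetic field of the current generation away from the origin, where it would be compressed too much.

\paragraph*{Exact solutions.} We study one generation in an arbitrary ambient flow from a suitable class. We build an approximate solution of very high order, in the spirit of \cite{Gr}, and correct it by a stability estimate whose exponent does not involve the (very large) current. The generations interact only through potential flows, and a fixed point argument makes all the ambient flows consistent.

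\section*{Organisation of the paper}
Section \ref{s:tools} contains the reformulation of the equations and two weighted estimates. Section \ref{s:stab} proves the stability estimate, Section \ref{s:gen} constructs one generation, and Section \ref{s:proof} assembles them.

\subsection*{Notation}
We write $a^\perp=(-a_2,a_1)$, $\{f,g\}=\nabla^\perp f\cdot\nabla g$ and $\cK=\nabla^\perp\Delta^{-1}$. The Leray projector is $\mathbb P$, and $\mathbb B_r$ is the ball of radius $r$ about the origin. A function is \emph{even}, or \emph{odd}, if it is so in each variable separately. A field is \emph{symmetric} if it equals $\nabla^\perp\psi$ with $\psi$ odd. For such a field we put $\wh V=(V_1/x_1,V_2/x_2)$, which is even. We fix a radial mollifier $\phi$ supported in $\mathbb B_1$, and a smooth $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\section{Tools}\label{s:tools}

\subsection{Reformulation of the equations}

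Let $\nu=\nu_0$ for \eqref{odd} and $\nu=2\nu_0$ for the full model. Since $\nabla u^\perp=\nabla^\perp u-(\curl u)\,{\rm Id}$, the momentum equation reads, as in \cite{FV},
\[
\rho\big(\p_t+(u-2b)\cdot\nabla\big)u+\nabla\Pi=0,\qquad b=\tfrac\nu2\nabla^\perp\log\rho,\qquad \Pi=\pi-\nu_0\rho\curl u .
\]
Put $V=u-b$, $A=\nu(\sqrt\rho-1)$ and $D_t=\p_t+V\cdot\nabla$. Then $D_t\rho=0$ and $D_tb=b\cdot\nabla V$, so the system is equivalent to
\begin{equation}\label{M}
D_tA=0,\quad \rho D_tV+\nabla\Pi=B\cdot\nabla B,\quad\nabla\cdot V=0,\qquad B=\nabla^\perp A,\quad \rho=(1+\kappa A)^2,
\end{equation}
with $\kappa=1/\nu$ and $u=V+B/\sqrt\rho$. The case $\kappa=0$ is \eqref{mhd}. From now on $\kappa$ is fixed, and constants may depend on it.

Let $U$ be a given symmetric field, the \emph{ambient flow}. A \emph{triple} $(A,\eta,\omega)$ consists of an even function and two odd ones, smooth in $x$ and supported in $\mathbb B_1$. We set $v=\cK\omega$, $V=U+v$, and consider the system
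\begin{equation}\label{E}
\begin{aligned}
\cE_1&:=D_tA=0,\\
\cE_2&:=D_t\eta-\{A,\Delta A\}-\tfrac12\{\rho,|V|^2\}=0,\\
\cE_3&:=\omega-\eta+\curl\big((\rho-1)V\big)=0 .
\end{aligned}
\end{equation}
For $U=0$ this is \eqref{M}, written with the unknown $\eta=\curl(\rho V)$ of \cite{FGS}. In general, $\cE_3=0$ gives $\curl(\rho V)=\eta+\curl U$. Comparing curls, we see that any triple with $\cE_3=0$ satisfies
\begin{equation}\label{vel}
\rho D_tV+\nabla\Pi=B\cdot\nabla B+\p_tU+(\curl U)V^\perp+E,\qquad E=\cK\cE_2-(D_t\rho)V .
\end{equation}
With another pressure, this is
\begin{equation}\label{vel2}
\rho\,\p_tv+\nabla\widetilde\Pi=F+E,\qquad F=B\cdot\nabla B-\omega V^\perp-(\rho-1)(\p_tU+V\cdot\nabla V).
\end{equation}

\subsection{Transport estimates in conormal norms}

Given a \emph{resolution} $\epsilon\in(0,1/10)$, put
\[
r=(|x|^2+\epsilon^2)^{1/2},\qquad \bx_i=(x_i^2+\epsilon^4/r^2)^{1/2},\qquad Z^\gamma=\bx_1^{\gamma_1}\bx_2^{\gamma_2}\p^\gamma ,
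\]
\[
[f]_m=\sum_{|\gamma|=m}|Z^\gamma f|,\qquad |f|_m=\sum_{k\le m}[f]_k,\qquad\|f\|_m=\sup_x|f|_m .
\]
The weights $\bx_i$ increase with $\epsilon$. One has $r/2\le\max\bx_i\le r$ and $\bx_1\bx_2\approx|x_1x_2|+\epsilon^2$. The Leibniz rule holds for $Z^\gamma$, and $|\p_if|_m\le|f|_{m+1}/\bx_i$. For symmetric $V$,
\begin{equation}\label{grad}
\wh V_1+\wh V_2=-\sum_ix_i\p_i\wh V_i,\qquad |\nabla V|_m\le C_m\big(|\wh V|_{m+1}+|\curl V|_m\big).
\end{equation}
For the last bound, if $|x_1|\le|x_2|$, write $\p_2V_1=x_1\p_2\wh V_1$ and $\p_1V_2=\p_2V_1+\curl V$.

These norms are almost insensitive to a hyperbolic strain, however large, where $|x|\gg\epsilon$.

\begin{lemma}\label{l:tr}
Let $V$ be symmetric, let $\epsilon(t)$ be Lipschitz and non-increasing, and let $W=1$ or $W=\bx_1\bx_2$. Put $\lambda=[\wh V]_1+\epsilon^2r^{-2}|\wh V|$. For $|\gamma|=m$,
\[
D_t\big(W|Z^\gamma f|\big)\le W\Big(|Z^\gamma D_tf|+C_m\lambda[f]_m+C_m\sum_{k=2}^m\big([\wh V]_k+[\wh V]_{k-1}\big)[f]_{m+1-k}\Big).
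\]
\end{lemma}

\begin{proof}
Commute $\p^\gamma$ with $\sum\wh V_ix_i\p_i$. The only terms in which $\wh V$ is not differentiated are $-\gamma_i\wh V_i\p^\gamma f$, and the others have the stated form. The variation of $\epsilon$ contributes with a good sign. So it is enough to bound $c_i=D_t\log\bx_i-\wh V_i$ at fixed $\epsilon$. We compute
\[
c_1=-\frac{\epsilon^4}{r^2\bx_1^2}\cdot\frac{(2x_1^2+\epsilon^2)\wh V_1+x_2^2(\wh V_1+\wh V_2)}{r^2}.
\]
Hence $|c_1|\le C\lambda$ by \eqref{grad}, and likewise for $c_2$. Finally, $D_t\log(\bx_1\bx_2)=c_1+c_2+\wh V_1+\wh V_2$.
\end{proof}

\subsection{Elliptic estimates}

The first bound below is a version of the key lemma of Kiselev and \v Sver\'ak \cite{KS}.

\begin{lemma}\label{l:bs}
Let $f$ be smooth, odd and supported in $\mathbb B_1$. Put $v=\cK f$ and $\mathsf q_f(r)=\frac1\pi\int_{|y|>r}y_1y_2|y|^{-4}f\,dy$. Then, on $\R^2$:
\begin{enumerate}
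\item[(a)] $|\wh v-\mathsf q_f(r)(1,-1)|\le C\|f\|_1$, and $[\wh v]_m\le C_m\|f\|_{m+1}$ for $m\ge1$;
\item[(b)] $[\wh v]_m\le C_m\big(\|f\|_m+|\log(h\epsilon)|\sup[f]_m+h\|f\|_{m+1}\big)$ for $m\ge1$ and $0<h<1$;
\item[(c)] if $f=0$ on $\mathbb B_d$, then $\|\wh v\|_m\le C_md^{-2}|\log\epsilon|^3\sup\big(\bx_1\bx_2|f|_{m+1}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x$, say with $|x_1|\le|x_2|$, and freeze $r=r(x)$. Put $\psi(z)=\Delta^{-1}f(z)+\mathsf q_f(8r)z_1z_2$. The potential of $f\mathbf 1_{|y|>8r}$ is odd and harmonic in $\mathbb B_{8r}$, and its Taylor polynomial of degree three is $-\mathsf q_f(8r)z_1z_2$. The rest of $f$ has mean zero. Hence, for $|z|\le2r$,
\begin{equation}\label{psi}
|\psi(z)|\le Cr^4\int_{|y|>8r}\frac{|f|}{|y|^4}\,dy+C\int_{|y|<8r}|f|\,\Big|\log\frac{|z-y|}r\Big|\,dy\le Cr^2\|f\|_0 .
\end{equation}
Rescale so that $r=1$, and work in the ball of radius $1/10$ about $x$. There $\bx_2\approx1$.

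We claim that it suffices to bound $u_{a,b}=\bx_1^a\p_1^a\p_2^b\nabla\psi$ for $a+b\le m+1$. Indeed, division by $x_i$ is harmless if $|x_i|\ge1/100$. Otherwise we write, for instance, $\p_2\psi/x_1=\int_0^1\p_1\p_2\psi(\theta x_1,x_2)\,d\theta$, and use $\theta\bx_1(x)\le C\bx_1(\theta x_1,x_2)$.

The equation $\Delta\psi=f$ gives $|u_{a,b}|\le C\bx_1|f|_m+C|u_{a-1,b+1}|$ for $a\ge1$. We are left with $\nabla\p_2^b\psi$, $b\le m+1$. Apply the interior gradient estimate successively to $\Delta\p_2^b\psi=\p_2^bf$, on shrinking balls. This proves (a).

For (b), use at the last step the classical interior bound
\[
|\nabla^2g|\le C\big(\sup|g|+|\log h'|\sup|\Delta g|+h'\sup|\nabla\Delta g|\big),
\]
with $g=\p_2^m\psi$ and $h'=h\epsilon^2$.

For (c), normalise the supremum to $1$. The integral of $|f|$ over any dyadic annulus is at most $C|\log\epsilon|$, and $|f|\le C\epsilon^{-2}$. So $|\mathsf q_f|\le Cd^{-2}|\log\epsilon|$, and the first inequality in \eqref{psi} gives $|\psi|\le Cr^2d^{-2}|\log\epsilon|^3$. In the rescaled ball, $|f|_{m+1}\le Cd^{-2}/\bx_1$. The integral of $1/\bx_1$ against $|z-y|^{-1}$ is at most $C|\log\epsilon|^2$, so the same gradient estimates apply.
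\end{proof}

\section{Stability estimates}\label{s:stab}

In this section $U$ and $\p_tU$ are bounded in every $H^m$. When $E=0$, equation \eqref{vel} and the equation $D_tB=B\cdot\nabla V$ form a symmetric hyperbolic system with a pressure, which solves
\begin{equation}\label{press}
\nabla\cdot\Big(\frac{\nabla\Pi}\rho\Big)=\p_i\Big(\frac{B_j}\rho\Big)\p_jB_i-\p_iV_j\p_jV_i+\nabla\cdot\frac{\p_tU+(\curl U)V^\perp}\rho .
\end{equation}
Thus $\nabla\Pi$ is as regular as $(V,B)$. The usual energy method gives a unique local solution of \eqref{E}, smooth in $x$, which continues as long as $\|(V,B)\|_{H^4}$ is bounded. Its support is contained in the image of the initial support under the flow of $V$.

That method would put $\int\|\nabla B\|_{L^\infty}$ in an exponent, which we cannot afford. We avoid it by using the Lagrangian displacement, as in \cite{FR}. Bars refer to the approximate solution.

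\begin{prop}\label{p:stab}
For each $K\ge1$ there is $M$ such that the following holds for large $N$. Let $(\bar A,\bar\eta,\bar\omega)$ be a triple on $[0,T]$, $T\le1$, with $|\kappa\bar A|\le1/10$, $\cE_3=0$ and $\|\cE_1\|_{H^1}+\|\cE_2\|_{L^2}\le e^{-MN}$. Assume that
\begin{gather}
\|(\bar V,\bar B)\|_{H^5}+\|(U,\p_tU)\|_{H^6}+\|\bar D_t\bar V\|_{L^\infty}\le e^{KN},\label{s1}\\
\int_0^T\big(\|\nabla\bar V\|_{L^\infty}+\|\nabla(\bar B\cdot\nabla\bar B)\|_{L^\infty}+\|(\bar B\cdot\nabla)\nabla\bar V\|_{L^\infty}\big)dt\le KN,\label{s2}\\
\|\bar B(0)\|_{W^{1,\infty}}\big(1+\sup_{t,x}|\nabla\bar B|\big)\le1,\qquad \sup_{t,x}|\bar B|\;\sup_{t,x}|\bar D_t\bar V|\le1 .\label{s3}
\end{gather}
Then the solution of \eqref{E} with the same data exists on $[0,T]$, and $\|(V-\bar V,B-\bar B)\|_{H^4}\le e^{-5KN}$.
\end{prop}

\begin{proof}
We work on an interval where the conclusion holds, and improve it. There $(V,B)$ satisfies \eqref{s2} with $KN+1$ in place of $KN$. Call $\mathsf l(t)$ its integrand, and put $\mathsf b=1+\sup_{t,x}|\nabla B|$. Constants $C$ may depend on $K$, but not on $M$.

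\medbreak\noindent\textbf{Step 1: a linear estimate.} Suppose that
\begin{equation}\label{lin}
\rho D_tY=B\cdot\nabla H+H\cdot\nabla B+f_1,\qquad D_tH+Y\cdot\nabla B=B\cdot\nabla Y+H\cdot\nabla V+f_2 .
\end{equation}
Define $X$ by $D_tX=Y+X\cdot\nabla V$, $X(0)=0$. Put $G=H+X\cdot\nabla B$ and $G'=G-B\cdot\nabla X$. Since $D_t$ commutes with $B\cdot\nabla$, we find
\begin{align*}
\rho D_tY&=B\cdot\nabla G+G'\cdot\nabla B-X\cdot\nabla(B\cdot\nabla B)+f_1,\\
D_tG&=B\cdot\nabla Y+G\cdot\nabla V+X_i(B\cdot\nabla)\p_iV+f_2,\\
D_tG'&=G'\cdot\nabla V+f_2 .
\end{align*}
So the energy $\mathcal F^2=\int\rho|Y|^2+|G|^2+|X|^2+\mathsf b^2|G'|^2$ satisfies
\begin{equation}\label{en}
\frac12\frac d{dt}\mathcal F^2\le C(1+\mathsf l)\mathcal F^2+\int f_1\cdot Y+2\mathsf b\|f_2\|_{L^2}\mathcal F,\qquad\|H\|_{L^2}\le C\mathsf b\mathcal F .
\end{equation}

\medbreak\noindent\textbf{Step 2: the difference in $L^2$.} The pair $Y=V-\bar V$, $H=B-\bar B$ solves \eqref{lin} with
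\begin{align*}
f_1&=-\nabla(\Pi-\bar\Pi)+(\curl U)Y^\perp-\rho Y\cdot\nabla\bar V-(\rho-\bar\rho)\bar D_t\bar V-H\cdot\nabla H-E,\\
f_2&=Y\cdot\nabla H-H\cdot\nabla Y-\nabla^\perp\cE_1 .
\end{align*}
The first two terms of $f_1$ are orthogonal to $Y$. The quadratic terms contribute at most $C\mathsf b^2e^{-5KN}\mathcal F^2\le\mathcal F^2$. As $D_t(A-\bar A)=-Y\cdot\nabla\bar A-\cE_1$, condition \eqref{s3} gives
\[
\|(\rho-\bar\rho)\bar D_t\bar V\|_{L^2}\le C\int_0^t\mathcal F+e^{(C-M)N}.
\]
By Gr\"onwall's lemma, $\|(Y,H)\|_{L^2}\le e^{(C-M)N}$.

\medbreak\noindent\textbf{Step 3: a bound in $H^5$.} Let $e_1,e_2$ be the images of the coordinate vector fields under the flow of $V$. They have determinant one, and $W^{1,\infty}$ norm at most $e^{CN}$. For $|\gamma|=5$, let $\cD_\gamma$ be the homogeneous differential operator with symbol $(e_1\cdot\xi)^{\gamma_1}(e_2\cdot\xi)^{\gamma_2}$. These operators control $\nabla^5$ up to a factor $e^{CN}$.

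Write $\simeq$ for equality up to terms bounded by $e^{CN}$ in $L^2$. We have such a bound for $(V,B)$ in $H^4$, hence for $\rho-1$ in $H^5$ and, by \eqref{press}, for $\nabla\Pi$ in $H^4$. Let $f\in\{V,B\}$ and $\widetilde B\in\{B,B/\rho\}$. We have $D_te_i=e_i\cdot\nabla V$, and $[e_i,\widetilde B]=\sum_k\p_i\widetilde B_k(0)\,e_k$, with coefficients evaluated at the initial position. Therefore
\begin{gather*}
\cD_\gamma D_tf\simeq D_t\cD_\gamma f+\cD_\gamma V\cdot\nabla f,\qquad \cD_\gamma(\rho^{-1}\nabla\Pi)\simeq\rho^{-1}\nabla\cD_\gamma\Pi,\\
\cD_\gamma(\widetilde B\cdot\nabla f)\simeq\widetilde B\cdot\nabla\cD_\gamma f+\cD_\gamma\widetilde B\cdot\nabla f+\sum_{|\gamma'|=5}c_{\gamma\gamma'}\cD_{\gamma'}f ,
\end{gather*}
where $|c_{\gamma\gamma'}|\le C/\mathsf b$ by \eqref{s3}. Also $\cD_\gamma(B/\rho)\simeq\rho^{-1}\cD_\gamma B$.

Divide \eqref{vel} by $\rho$ and apply $\cD_\gamma$. The pairs $(Y_\gamma,H_\gamma)=(\cD_\gamma V,\cD_\gamma B)$ solve \eqref{lin} with
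\[
f_1\simeq-\nabla\cD_\gamma\Pi+(\curl U)Y_\gamma^\perp-\rho Y_\gamma\cdot\nabla V+\sum O(\mathsf b^{-1})H_{\gamma'},\qquad f_2\simeq\sum O(\mathsf b^{-1})Y_{\gamma'} .
\]
Since $\nabla\cdot V=0$, we have $|\nabla\cdot Y_\gamma|\le e^{CN}\sum|Y_{\gamma'}|$. So the pressure contributes at most $e^{CN}\sum\mathcal F_{\gamma'}$ to \eqref{en}. Summing over $\gamma$, we get $\|(V,B)\|_{H^5}\le e^{CN}$.

Interpolation with Step 2 bounds the difference in $H^4$ by $e^{(C-M/5)N}$. For large $M$ this improves the assumed bound.
\end{proof}

\section{Analysis of a single generation}\label{s:gen}

Fix integers $J\ge J_0$ and $J'\in\{J,J+1\}$, and real numbers $N\ge N_*(J)$ and $S\in[N,N^2]$. Here $J_0$ is a large absolute constant, and $N_*(J)$ is large in terms of $J$. Set
\begin{gather*}
L=e^N,\quad\Lambda=L^{100},\quad\beta=L^{-J^2},\quad\delta=L^{-J^4},\quad\ell=L^{-J^5},\quad\ell_*=L^{-40}\ell,\quad\mu=\beta\ell^2,\\
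N'=J^{15}N,\qquad Q=(J')^7J^{15},\qquad S'=QS\in[N',(N')^2].
\end{gather*}
Other primed letters denote the same expressions in $J',N'$. Constants $C$ are absolute, and $C_J$ may depend on $J$. In particular $L^{CJ}\le\beta^{-1/100}$ and $\delta\le\beta^{10J}$. Unless stated otherwise the resolution is $\ell_*$, and $r_*$ is the corresponding function $r$.

For an ambient flow $U$, put
\[
q_U(t)=\p_1U_1(t,0),\qquad d(t)=\delta\exp\Big(-\int_0^tq_U\Big),\qquad d_-(t)=\min_{[0,t]}d,\qquad R=d^2/\ell^2 .
\]
The number $d$ will be the thickness of the magnetic sheet.

\begin{definition}\label{d:adm}
The flow $U$ is \emph{admissible} if there are times $t_1<t_2<t_3=t_2+N/S\le1$, with $d(t_1)=\ell\beta^{-3/4}$ and $d(t_2)=\ell$, such that the following holds on $[0,t_3]$.
\begin{enumerate}
\item[(H1)] $|U|\le1/4$ and $U=U^{\rm o}+U^{\rm i}$, with both parts symmetric and $\supp U^{\rm i}\subset\overline{\mathbb B}_2$. For all $m$,
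\[
\|(U^{\rm o},\p_tU^{\rm o})\|_{H^m}\le K_mL^m,\qquad|\nabla^m(U^{\rm i},\p_tU^{\rm i})|\le K_m\ell^{10}(\Lambda/r_*)^m .
\]
The constants $K_m$ depend only on $\phi$ and $\chi$; they arise in Section \ref{s:proof}.
\item[(H2)] $\int_0^{t_3}\|\nabla U\|_{L^\infty}\le J^8N$ and $\int_0^{t_3}\sup_{\mathbb B_1}\sum_i|x_i\p_i\wh U|\le\sqrt N$.
\item[(H3)] There is a continuous function $\bar d$ which decreases from $\bar d(0)=\delta$ to $\ell^{1/4}$, then goes monotonically up to $\ell^{1/6}$ and back to $\ell^{1/4}$ exactly $J$ times, and then keeps decreasing, such that $\log(d/\bar d)$ has total variation at most $N$. From the first time at which $d=\ell^{1/2}$, one has $S/2\le q_U\le2S$.
\end{enumerate}
\end{definition}

Monotonicity is meant in the wide sense. From (H1), since $\wh U$ is even,
\begin{equation}\label{Ubd}
|\nabla^m\wh U|\le C_m\big(L^{m+3}+\ell^8(\Lambda/r_*)^m\big),\qquad|\wh U-q_U(1,-1)|\le C(L^5|x|^2+\ell^8).
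\end{equation}
From (H3), on $[0,t_2]$,
\begin{equation}\label{dbd}
d^2\le L^Cd_-,\qquad d_-^2/d\ge L^{-C}\ell,\qquad d=d_-\ \text{ once }d_-\le\ell^{1/2}.
\end{equation}

We now define the strain which the generation has to produce. We use the variables
\[
s=\frac SN(t-t_2),\qquad\xi_i=\frac1N\log\frac\ell{|x_i|},\qquad\zeta=\min(\xi_1,\xi_2).
\]
The interval $[t_1,t_3]$ becomes $[s_1,1]$ with $s_1\ge-2J^2$. On it, $q_0(s):=q_U/S$ lies in $[1/2,2]$; we extend $q_0$ by a constant for $s>1$.

Fix a smooth non-decreasing $g_1$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Fix a smooth $g_2$ with values in $[-4,0]$, such that $g_2=0$ on $(-\infty,1]$, $g_2(2)=-4$, $g_2\le-1$ on $[2,3]$, and $g_2=-1$ on $[3,\infty)$. Set
\begin{equation}\label{q}
q(\zeta,s)=q_0(s)+p(s)\,g_1(\zeta)+Q\,g_1(Qs)\,g_2(\zeta).
\end{equation}
The smooth function $p$ equals $6Qg_1(Qs)$ for $s\le2/Q$, decreases on $[2/Q,3/Q]$, and vanishes on $[3/Q,40/Q]$. Afterwards it takes values in $[0,2Q]$, and is chosen so that
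\begin{equation}\label{prog}
\bar d'(s)=\delta'\exp\Big(N\int_{3/Q}^s(p-Q)\Big)
\end{equation}
moves as in (H3) with primed parameters, and reaches $(\ell')^2$ before $s=1/2$. We also require $p=0$ once $\bar d'\le(\ell')^{1/3}$. This is possible because the total variation of $\log\bar d'$ that is needed is at most $(J')^6N'$, while $NQ=(J')^7N'$. The function $p$ depends only on $J$ and $J'$.

This section proves the following statement.

\begin{prop}\label{p:gen}
For each admissible $U$, system \eqref{E} has a solution on $[0,t_3]$ with the properties below. Its data depend only on $q_U$, and continuously so.
\begin{enumerate}
\item[(P1)] The data are supported in $\mathbb B_{L^8\delta}$, and $\|(A,\eta)(0)\|_{C^k}\le\ell$ for $k\le J/20$.
\item[(P2)] $\|v\|_{L^2\cap L^\infty}+\|\p_tv\|_{L^2}+\|F\|_{L^2}+\|B\|_{L^\infty}\le\ell^{1/2}$ and $\|v\|_{H^4}\le\ell^{-20}$. As long as $d_-\ge\ell^{1/8}$, also $\|(\nabla v,\nabla B)\|_{L^\infty}\le\beta^{1/4}$.
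\item[(P3)] $\int_0^{t_3}\|\nabla v\|_{L^\infty}\le CQN$ and $\int_0^{t_3}\sup_{\mathbb B_1}[\wh v]_1+\int_0^{t_2}\|\wh v\|_{L^\infty}\le C_J$.
\item[(P4)] $|\wh V-Sq(\zeta,s)(1,-1)|\le C_JS/N$ for $t\ge t_2$ and $|x|\le L^{-5}$.
\item[(P5)] There is a function $\vartheta$, initially equal to $1$ on the support of the data and to $0$ on $\mathbb B_{\ell^2}$, with $|\nabla\vartheta|\le Lr_*/\ell_*^2$ and $|D_t\vartheta|\le\beta^{1/4}$.
\item[(P6)] $\|\omega(t_2)\|_{L^\infty}\ge S/N$, $\|\nabla B(t_2)\|_{L^\infty}\le1$, and $\sup_{t\le t_1}\|\Delta A\|_{L^\infty}\ge\beta^{-1/2}$.
\end{enumerate}
\end{prop}

\subsection{An Euler flow with prescribed strain}\label{ss:euler}

We first solve the inverse problem for the limit model.

\begin{lemma}\label{l:model}
There is a function $\bar\Theta(s,\xi)$ on $[s_1,1]\times\R^2$, bounded by $CQ$ and $C_J$-Lipschitz, which is constant along the flow $\dot\xi=q(\zeta,s)(-1,1)$ and satisfies
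\begin{equation}\label{diag}
\bar\Theta(s,z,z)=\p_\zeta q(z,s)\qquad\text{for all }z .
\end{equation}
At $s=0$ it is supported in $\{0\le\xi_1+\xi_2\le6,\ -4\le\xi_2\le\xi_1\}$, and it depends continuously on $q_0$.
\end{lemma}

\begin{proof}
The flow is bi-Lipschitz and preserves $z=(\xi_1+\xi_2)/2$. For a point with $\xi_2<\xi_1$ at $s=0$, let $\tau\in(0,\infty]$ be the first time at which it reaches the diagonal. Set
\[
\bar\Theta(0,\xi)=g_1(\xi_2+4)\big(p(\tau)g_1'(z)+Q\,g_1(Q\tau)g_2'(z)\big),
\]
and set $\bar\Theta(0,\xi)=0$ for $\xi_2\ge\xi_1$. We have $q\ge1/2$ if $\zeta\le1$, and also if $s\le2/Q$. So $\tau$ is Lipschitz where $0\le z\le1$ and $\xi_2\ge-4$, and $\min(\tau,1/Q)$ is Lipschitz everywhere. Thus $\bar\Theta(0)$ is Lipschitz. We transport it by the flow.

Both sides of \eqref{diag} vanish if $s\le0$ or $z\notin[0,3]$. In the other cases the cut-off plays no role, since points with $\xi_2\le-3$ cannot reach $\zeta\ge0$ by $s=1$. If $z\le1$ or $s\le2/Q$, a point on the diagonal is there for the first time, and \eqref{diag} holds.

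Let now $1<z\le3$ and $s>2/Q$. On $[1/Q,2/Q]$ we have $q\ge2Q$ for $\zeta\ge1$. So the points with $\tau\le1/Q$ have entered $\{\xi_1\le1\}$ by time $2/Q$, and they never leave it. A point on the diagonal therefore has $\tau>1/Q$, and carries the value $Qg_2'(z)$, as required.
\end{proof}

Mollify at scale $1/N$ in $\xi$, and put
\[
\omega_\flat(y)=\frac{\pi S}{2N}\,{\rm sgn}(y_1y_2)\,\big(\phi_{1/N}*\bar\Theta(0)\big)(\xi(y)).
\]
With $\p_1^{-1}=\int_0^{y_1}$, define
\[
\Psi=\chi\Big(\frac{|y_1|}{L^2\ell}\Big)\p_1^{-2J-2}\omega_\flat,\qquad\omega_\sharp=\p_1^{2J+2}\Psi .
\]
The function $\Psi$ is odd. On its support, $L^{-11}\ell\le|y_1|\le2L^2\ell$ and $2L^{-4}\ell\le|y_2|\le L^5\ell/2$. Since $\omega_\flat=0$ for $|y_1|\ge L\ell$, we have, for $k\le2J+2$,
\begin{equation}\label{Psi}
|y^\gamma\p^\gamma\p_1^k\Psi|\le C_{\gamma,J}L^{CJ}\ell^{2J+2-k},\qquad|y^\gamma\p^\gamma(\omega_\sharp-\omega_\flat)|\le C_{\gamma,J}\frac S{NL}.
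\end{equation}

From now on $y=y(t,x)=(x_1d/\ell,\,x_2\ell/d)$. These coordinates preserve area and follow the linear part of $U$. Let $\omega^*$ be the solution on $[t_1,t_3]$ of the Euler equation
\[
D^*\omega^*=0,\qquad D^*=\p_t+V^*\cdot\nabla,\qquad V^*=U+\cK\omega^*,\qquad\omega^*(t_1)=\omega_\sharp(y(t_1,\cdot)).
\]
For $t<t_1$ we set $\omega^*=0$ and $V^*=U$.

\begin{lemma}\label{l:euler}
Let $\Lambda_m=\Lambda^{\max(m-2,0)}$. On $[t_1,t_3]\times\R^2$ we have $|\omega^*|\le CQS/N$ and, for $m\ge1$,
\begin{gather}
[\omega^*]_m\le C_{m,J}\Lambda_mS/N^2,\qquad[\wh{\cK\omega^*}]_m\le C_{m,J}\Lambda_mS/N,\label{e1}\\
\big|\wh{\cK\omega^*}-S\big(q(\zeta,s)-q_0(s)\big)(1,-1)\big|\le C_JS/N.\label{e2}
\end{gather}
On the support of $\omega^*$ one has $L^{-16}\ell^2\le|x_1x_2|\le L^8\ell^2$.
\end{lemma}

\begin{proof}
Put $\Theta=\frac{2N}{\pi S}\omega^*$ and use the time $s$. Then $|\Theta|\le CQ$, and initially $[\Theta]_m\le C_{m,J}/N$ for $m\ge1$. We argue by continuity, assuming that
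\[
[\Theta]_1+[\Theta]_2\le1,\qquad\supp\Theta\subset\{L^{-9}\ell\le|x|\le\delta\}.
\]

By Lemma \ref{l:bs}(a) and \eqref{grad}, $\int\|\nabla V^*\|_{L^\infty}dt\le C_JN$. The usual Sobolev estimates then give the rough bounds $\|\Theta\|_m\le e^{C_{m,J}N}$. With a suitable $h=e^{-C_{m,J}N}$, Lemma \ref{l:bs}(b) becomes
\[
[\wh{\cK\Theta}]_m\le C_{m,J}\big(1+\|\Theta\|_m+N\sup[\Theta]_m\big).
\]
By Lemma \ref{l:bs}(a) and \eqref{Ubd}, on the support $\lambda\le C_JS/N$ and $[\wh U]_m\le C_m\Lambda_m$. Lemma \ref{l:tr} first gives $[\Theta]_1\le C_J/N$. If \eqref{e1} holds at all orders below $m\ge2$, it then gives
\[
\frac d{ds}[\Theta]_m\le C_{m,J}\big(\sup[\Theta]_m+\Lambda_m/N\big)
\]
along trajectories. Here we used $\Lambda_k\Lambda_{m+1-k}\le\Lambda_m$, and the factor $[\Theta]_1$ has absorbed the loss $N$ in the term $k=m$. This proves \eqref{e1}.

Let $e(s)$ be the supremum of $|\Theta-\bar\Theta|$ over the first quadrant. In polar coordinates,
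\[
\mathsf q_{\omega^*}(\ell L^{-z})=S\int_{-\infty}^z\int_0^{\pi/2}\Theta\big(\ell L^{-z'}(\cos\theta,\sin\theta)\big)\sin2\theta\,d\theta\,dz' .
\]
Only $-J^5\le z'\le40$ occurs in $\mathsf q_{\omega^*}(r_*)$. The logarithms of $\sin\theta$ and $\cos\theta$ are integrable and $\bar\Theta$ is Lipschitz. So, by \eqref{diag}, the inner integral is $\p_\zeta q(z',s)+O(e+C_J/N)$. By Lemma \ref{l:bs}(a), the left-hand side of \eqref{e2} is at most $C_JS(e+1/N)$.

In $\mathbb B_\delta$, the velocity $d\xi/ds=-\wh V^*/S$ of the particles thus differs from that of Lemma \ref{l:model} by at most $C_J(e+1/N)$. Hence $e(s)\le C_J/N+C_J\int_{s_1}^se$. This gives $e\le C_J/N$ and \eqref{e2}.

By \eqref{grad}, $x_1x_2$ changes at most by a factor $C_J$ along the trajectories in the support. By \eqref{e2} and \eqref{Ubd},
\begin{equation}\label{shell}
|\wh V^*_i|\le3S\qquad\text{for }L\ell\le|x|\le L^{-5}.
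\end{equation}
So the support stays in $\{L^{-8}\ell\le|x|\le L^{CJ^2}\ell\}$. This closes the argument.
\end{proof}

\subsection{Geometry of the support}

Let $\cR_t$ be the image under the flow of $V^*$ of
\[
\cR_0=\{|x_1|\le L^7\delta,\ \ L^{-5}\delta\le|x_2|\le L^6\delta\}.
\]
By \eqref{Ubd}, each $y_i$ changes only by a factor $1+O(\delta)$ along trajectories of $U$ in $\mathbb B_{L^7\delta}$. So $\cR_t$ contains $\mathcal S_t=\{x:y(t,x)\in\supp\Psi\}$ for $t\le t_1$, and it contains $\supp\omega^*$ afterwards.

\begin{lemma}\label{l:geo}
On $\cR_t$ we have $L^{-31}\ell\le|x|\le1/2$. For $t\le t_2$ and any resolution $\epsilon\le d_-$,
\[
|x|\ge L^{-13}d_-,\qquad|x|\ge L^{-C}d,\qquad\min\bx_i\ge L^{-C}\epsilon^2/d .
\]
For $t\ge t_2$ and the resolution $\ell_*$, we have $\min\bx_i\ge L^{-C}\ell$.
\end{lemma}

\begin{proof}
The upper bound follows from $|V^*|\le1/3$. By \eqref{grad}, (H2) and \eqref{e1}, the product $x_1x_2$ changes at most by a factor $L$ along any trajectory.

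Let $t\le t_2$. As long as a trajectory stays in $\mathbb B_{L^{-5}}$, \eqref{Ubd} and \eqref{e2} give $L^{-6}d\le|x_2|\le L^7d$. The three bounds follow, since $\bx_1\bx_2\ge\epsilon^2/2$. A trajectory which has left that ball satisfies from then on $|x_1x_2|\ge L^{-13}d_-$. Both $\min|x_i|$ and $|x|^2$ are at least $|x_1x_2|$, so the bounds follow from \eqref{dbd}.

Let $t\ge t_2$. If $\xi_1+\xi_2\le60$ at $t_2$, then $|x|^2\ge|x_1x_2|\ge L^{-61}\ell^2$. Otherwise $-7\le\xi_2\le6$ at $t_2$, and $\dot\xi_2=q(\xi_2,s)+O(C_J/N)$ as long as $\xi_2\le29$. Up to $s=3/Q$ we get $\xi_2\le26$. On $[3/Q,40/Q]$ we have $q\le2-Q$ for $\zeta\ge2$, so $\xi_2$ falls below $2$. It stays there, because $q(2,s)\le2-2Q$ for all $s\ge3/Q$. This is the barrier mentioned in the Introduction. So $|x|\ge L^{-31}\ell$ in all cases.

At $t_2$ we have $|x|\le L^C(\ell+|x_1x_2|/\ell)$ on $\cR_{t_2}$. By \eqref{shell} and $|x|\le1$, this persists up to $t_3$ with a larger $C$. Hence $\min\bx_i\ge\bx_1\bx_2/r_*\ge L^{-C}\ell$.
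\end{proof}

\subsection{Correction of approximate solutions}

We work in two settings. The \emph{coarse} one has resolution $L^{-20}d_-(t)$, on $[0,t_1]$. The \emph{fine} one has resolution $\ell_*$, on $[0,t_3]$. In both we put $w=\ell^2/(\bx_1\bx_2)\le L^{81}$. We write
\[
f=\cO(a)\qquad\text{if}\qquad|f|_m\le C_{m,J}L^{CJ}\Lambda^ma\quad\text{on }\cR_t,\text{ for all }m,
\]
with $C$ independent of $m$. A coarse bound implies the corresponding fine bound.

Define
\[
\mathsf M(t)=\exp\int_0^t(\dot R/R)_+,\qquad\sm=\mathsf M/\mathsf M(t_1).
\]
Both $\sm$ and $\sm/R$ are non-decreasing. We use the following functions of time:
\[
\begin{array}{l|cccc}
&\sigma&\mathsf R&\sa&\se\\\hline
\text{coarse}&\ell^2/d_-^2&1&\beta^{1/2}\sigma&\beta\\
\text{fine, }t\le t_1&1/R&R&\beta^{-1/2}\sm/R&\beta^{1/2}\sm\\
\text{fine, }t>t_1&1&\beta^{-3/2}&\beta^{1/4}&\beta^{1/2}
\end{array}
\]
In each setting $\sa$ and $\se$ are non-decreasing and at most $\beta^{1/4}$. Since $R\ge\beta^{-3/2}$ on $[0,t_1]$,
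\begin{equation}\label{gain}
\sigma\se\le\beta^{1/4}\sa,\qquad(\beta+\beta^2\mathsf R)\,\sa\le2\beta^{1/4}\se .
\end{equation}

Lemmas \ref{l:bs} and \ref{l:geo} show that, for odd $f$ supported in $\cR_t$,
\begin{equation}\label{r1}
f=\cO(w)\quad\Longrightarrow\quad\wh{\cK f}=\cO(\sigma),
\end{equation}
and the last bound holds on all of $\R^2$. Lemma \ref{l:geo} and \eqref{dbd} give $\ell^2/\min\bx_i^2\le L^C\mathsf R$. So, if $f=\cO(\mu)$, $g=\cO(\mu)$ and $h=\cO(1)$, then
\begin{equation}\label{r2}
\{f,\Delta g\},\ \nabla\{f,\nabla g\}=\cO(\beta^2\mathsf Rw),\qquad\{f,h\},\ \nabla(fh)=\cO(\beta w).
\end{equation}

\begin{lemma}\label{l:linear}
Let $a(t)>0$ be non-decreasing and $W\in\{1,w\}$. Let $D^*f=g$, where $g$ and the initial value of $f$ are supported in $\cR_t$ and are $\cO(aW)$. Then $f=\cO(aW)$. The same holds for odd solutions of $D^*f+\cK f\cdot\nabla\omega^*=g$.
\end{lemma}

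\begin{proof}
In both settings, $|x|\ge L^7\epsilon$ on $\cR_t$. So (H2), \eqref{Ubd} and Lemma \ref{l:euler} give $\int\sup_{\cR_t}\lambda\,dt\le C\sqrt N$. They also give $[\wh V^*]_k+[\wh V^*]_{k-1}\le C_{k,J}\Lambda^{k-1}$ on $\cR_t$ for $k\ge2$. The first claim follows from Lemma \ref{l:tr} by induction on $m$, with a loss $C_{m,J}e^{C_m\sqrt N}\le C'_{m,J}L$.

In the second equation the new term is present only for $t\ge t_1$. By Hardy's inequality $\|\wh{\cK f}\|_{L^2}\le C\|f\|_{L^2}$. So \eqref{e1} gives
\[
\|\cK f\cdot\nabla\omega^*\|_{L^2}\le C_JSN^{-2}\|f\|_{L^2},\qquad\|\cK f\cdot\nabla\omega^*\|_{H^m}\le e^{C_{m,J}N}\|f\|_{H^{m-1}} .
\]
Energy estimates yield the rough bounds $\|f\|_m\le e^{C_{m,J}N}a$. Lemma \ref{l:bs}(a),(b) then gives $\|\wh{\cK f}\|_k\le C_{k,J}(N\|f\|_k+a)$ for $k\ge1$. By \eqref{e1}, for $m\ge1$,
\[
\|\cK f\cdot\nabla\omega^*\|_m\le C_{m,J}\frac SN\sum_{k=1}^m\Lambda^{m-k}\big(\|f\|_k+a\big).
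\]
As $(t_3-t_1)S/N\le C_J$, the same induction gives $f=\cO(a)$. Finally $w\ge L^{-C}$ on $\supp\omega^*$, so the new term is $\cO(aW)$ and the first claim applies.
\end{proof}

In the next lemma $A$ and $\eta$ are continuous in time, while $\omega$ may jump at $t_1$.

\begin{lemma}\label{l:corr}
In either setting, let $(A,\eta,\omega)$ be a triple supported in $\cR_t$ such that
\begin{gather}
A=\cO(\mu),\qquad\sigma(\eta-\omega^*),\ \sigma(\omega-\omega^*)=\cO(\beta^{1/4}w),\label{c1}\\
\cE_1=\cO(\mu\sa),\qquad\cE_2,\ \cE_3=\cO(\se w).\label{c2}
\end{gather}
Let $n$ be any integer depending only on $J$. One can add to the triple a correction of size $(\cO(\mu\sa),\cO(\se w),\cO(\se w))$, supported in $\cR_t$ and leaving $A(0)$, $\eta(0)$ unchanged, after which \eqref{c2} holds with an extra factor $\beta^n$.
\end{lemma}

\begin{proof}
Suppose \eqref{c2} holds with a factor $\theta\le1$. Solve, with zero data,
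\[
D^*a=-\cE_1,\qquad D^*e+\cK(e-\cE_3)\cdot\nabla\omega^*=-\cE_2 ,
\]
and add $(a,e,e-\cE_3)$ to the triple. Put $v'=\cK(e-\cE_3)$. By Lemma \ref{l:linear} and \eqref{r1},
\[
a=\cO(\theta\mu\sa),\qquad e=\cO(\theta\se w),\qquad\wh{v'}=\cO(\theta\sigma\se),\qquad\wh V-\wh V^*=\cO(\beta^{1/4}).
\]
Write $\langle\,\cdot\,\rangle$ for the increment of an expression under the correction. The new residuals are
\begin{align*}
&(V-V^*)\cdot\nabla a+v'\cdot\nabla(A+a),\\
&(V-V^*)\cdot\nabla e+v'\cdot\nabla(\eta-\omega^*+e)-\big\langle\{A,\Delta A\}+\tfrac12\{\rho,|V|^2\}\big\rangle,\\
&\big\langle\curl((\rho-1)V)\big\rangle .
\end{align*}
By \eqref{c1} and \eqref{r2}, the first is $\cO(\theta\mu(\beta^{1/4}\sa+\sigma\se))$. The other two are $\cO(\theta w(\beta^{1/4}\se+(\beta+\beta^2\mathsf R)\sa))$. By \eqref{gain}, the step gains $\beta^{1/4}$ and loses a fixed power $L^{CJ}$. So it replaces $\theta$ by $\beta^{1/8}\theta$, and it preserves \eqref{c1}. We repeat it $8n$ times.
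\end{proof}

\subsection{Amplification}

\paragraph{The sheet.} Let $\alpha(z)=z\,\chi(L^{-5}z)\,(1-\chi(2L^4z))$ and
\[
A_0(x)=\mu\,\alpha(|x_2|/\delta)\,\chi\big(|x_1|/(L^6\delta)\big).
\]
Transport $A_0$ by $U$, and take $\eta=\omega=0$. By Lemma \ref{l:linear} and \eqref{r2}, this triple satisfies \eqref{c1} and \eqref{c2} in the coarse setting. Lemma \ref{l:corr} gives a triple $(A^0,\eta^0,\omega^0)$ on $[0,t_1]$, with velocity $V^0$ and residuals $\cO(\ell^{2J}w)$. It satisfies $A^0=\cO(\mu)$ and $\eta^0,\omega^0=\cO(\beta w)$ in the coarse setting. We used this setting so that the sheet carries no unwanted waves at the frequencies which will be amplified.

At $t=0$ we have $A_0=\beta\ell|y_2|$ near $\mathcal S_0$. Along the trajectories ending in $\mathcal S_t$, \eqref{Ubd} gives $D^*(\beta\ell|y_2|)=\cO(\mu\delta)$. Apply Lemma \ref{l:tr} along them, and note that $\ell^2/d_-^2\le\delta+1/R$ by \eqref{dbd}. In the fine setting, which we use from now on, we obtain
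\begin{equation}\label{sheet}
A^0=\beta\ell|y_2|+\cO(\mu\varsigma),\qquad\wh V^0=q_U(1,-1)+\cO(\varsigma)\qquad\text{on }\mathcal S_t,\qquad\varsigma:=\delta+1/R .
\end{equation}

\paragraph{The gain.} Define
\[
I_0=1,\qquad I_{2l+1}=\int_0^tR^{-1}I_{2l},\qquad I_{2l+2}=\int_0^tR\,I_{2l+1},\qquad I=I_{2J}(t_1),\qquad\Gamma=\ell^{-1/6}.
\]
By (H3), $d^2/d_-^2\le L^2\Gamma$ and $L^{-2}\Gamma^J\le\mathsf M(t_1)\le L^2\Gamma^J$. Since $t\le1$, induction gives
\begin{equation}\label{I}
I_{2l},\ RI_{2l+1}\le\mathsf M,\qquad I_{2l}\le(L^2\Gamma)^l,\qquad RI_{2l+1}\le(L^2\Gamma)^l\,d^2/d_-^2 .
\end{equation}
Conversely, $R$ changes by a bounded factor in a time $L^{-4}$, by \eqref{Ubd}. Restrict the $2J$ variables of integration in $I$ to intervals of that length, placed at the successive minima and maxima of $\bar d$. This gives
\begin{equation}\label{Ilow}
I\ge L^{-CJ}\Gamma^J .
\end{equation}

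\paragraph{The wave.} Put $k_n(t)=(\beta\ell)^{n-2J}I_n(t)/I$, and
\[
e_l=k_{2l}\,(\p_1^{2l+2}\Psi)(y)\quad(0\le l\le J),\qquad a_l=-k_{2l+1}\,{\rm sgn}(y_2)\,(\p_1^{2l+1}\Psi)(y)\quad(0\le l<J).
\]
Then $e_J=k_{2J}\,\omega_\sharp(y)$, and $k_{2J}$ increases from $0$ to $1$ on $[0,t_1]$. Let $\psi_l=R^{-1}k_{2l}(\p_1^{2l}\Psi)(y)$. With time derivatives taken at fixed $y$, we have the exact identities
\begin{equation}\label{model}
\p_te_0=0,\qquad\p_ta_l+\{\psi_l,\beta\ell|y_2|\}=0,\qquad\p_te_{l+1}=\{\beta\ell|y_2|,R\,\p_{y_1}^2a_l\}\qquad(l<J).
\end{equation}
Since $\Delta=R\p_{y_1}^2+R^{-1}\p_{y_2}^2$, we also have
\begin{equation}\label{Kel}
\cK e_l=\nabla^\perp\psi_l-\cK(R^{-1}\p_{y_2}^2\psi_l).
\end{equation}

On $\mathcal S_t$ we have $\bx_i\approx|x_i|$ and $w\ge L^{-C}$. So \eqref{Psi} gives
\begin{equation}\label{size}
e_l,\ \ R\ell^{-2}\psi_l=\cO(\beta^{2l-2J}I_{2l}/I),\qquad a_l=\cO(\mu\beta^{2l-2J}I_{2l+1}/I).
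\end{equation}
Put $\sn=\beta^{-2J}\sm$ when $R\ge\delta^{-2}$, and $\sn=\delta$ otherwise. In the latter case $d=d_-$ and $\sm=1$. By \eqref{I} and \eqref{Ilow},
\[
e_J=\cO(\sm),\qquad e_l=\cO(\sn),\qquad a_l=\cO(\mu\sn/R)\qquad(l<J).
\]
In both cases,
\begin{equation}\label{small}
\varsigma\,(\sn+\sm)(1+\sn)\le\beta\sm .
\end{equation}

On $[0,t_1]$ we take the triple
\[
\Big(A^0+\sum a_l,\ \ \eta^0+\sum e_l,\ \ \omega^0+\sum e_l\Big).
\]
Insert it in \eqref{E}, and use \eqref{sheet} and \eqref{Kel}. The leading terms cancel by \eqref{model}. We estimate the rest by \eqref{r1} and \eqref{r2}.

In $\cE_1$ there remain the term $\cK e_J\cdot\nabla A^0=\cO(\mu\sm/R)$, the errors $\cO(\mu\varsigma\sn/R)$ from \eqref{sheet} and \eqref{Kel}, and the quadratic terms $\cO(\mu\sn(\sn+\sm)/R^2)$.

In $\cE_2$ and $\cE_3$, the remaining terms which are linear in the wave are $\cO(\varsigma(\sn+\sm)w)$. They are the errors from \eqref{sheet}, the terms with $R^{-1}\p_{y_2}^2a_l$, the terms $\cK e_l\cdot\nabla\eta^0$, and those involving $\rho$. The non-linear terms are $\cO((\sn+\sm)^2w/R)$.

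The residuals of the sheet are negligible, since $\sm\ge\ell^{J/5}$. By \eqref{small} we conclude that
\[
\cE_1=\cO(\mu\sm/R),\qquad\cE_2,\ \cE_3=\cO(\beta\sm w).
\]

At $t_1$ we have $\eta=\omega^*+\cO(\beta w)$. For $t>t_1$ we transport $A$ and $\eta$ by $V^*$, and take $\omega=\omega^*$. Then $\cE_1=0$, and $\cE_2,\cE_3=\cO(\beta^{1/2}w)$ by Lemma \ref{l:linear} and \eqref{r2}. So \eqref{c1} and \eqref{c2} hold on all of $[0,t_3]$.

\subsection{Closing the estimates}

Apply Lemma \ref{l:corr} in the fine setting. Then add to the velocity the solution $v'$ of
\[
v'=-\cK\cE_3-\mathbb P\big((\rho-1)v'\big).
\]
This makes $\cE_3=0$, and $\|v'\|_{H^6}\le e^{C_JN}\|\cE_3\|_{H^5}$. For any $M=M(J)$ we thus get a triple $(\bar A,\bar\eta,\bar\omega)$ with $\cE_3=0$ and $\|(\cE_1,\cE_2)\|_{H^3}\le e^{-MN}$. Up to the negligible contribution of $v'$,
\begin{equation}\label{final}
\begin{aligned}
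t\le t_1:&\quad\bar A=A^0+a_{J-1}+\cO\big(\mu\beta^{-1/2}\sm/R\big)+\textstyle\sum_{l<J-1}a_l,&\bar\omega&=e_J+\cO(\beta^{1/2}w),\\
t>t_1:&\quad\bar A=\cO(\mu),&\bar\omega&=\omega^*+\cO(\beta^{1/2}w).
\end{aligned}
\end{equation}
Here we used $e_l=\cO(\delta)$ for $l<J$, which follows from \eqref{I}, \eqref{Ilow} and \eqref{size}. In the same way $a_l=\cO(\mu\delta/R)$ for $l<J-1$. This also holds for $l=J-1$ if $R<\delta^{-2}$, and always $a_{J-1}=\cO(\mu\beta^{-2}\sm/R)$.

\paragraph{The hypotheses of Proposition \ref{p:stab}.} Terms containing only $A^0$ are estimated in the coarse setting. By Lemma \ref{l:geo},
\[
|\bar B|\le\ell^{3/4},\qquad|\nabla\bar B|\le\beta^{-2},\qquad\|(\bar v,\bar B)\|_{H^5}\le\ell^{-19}.
\]
By \eqref{r1}, $\wh{\bar V}-\wh V^*=\cO(\beta^{1/2})$ on $\R^2$. Also $|\bar\omega|\le CQS/N\le CQN$. With \eqref{grad} and Lemma \ref{l:euler}, this gives
\[
\int_0^{t_3}\|\nabla\bar v\|_{L^\infty}\le CQN,\qquad\nabla\bar V=\cO(1).
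\]
Hence $|(\bar B\cdot\nabla)\nabla\bar V|\le1$ by \eqref{r2}.

Next, expand $\nabla(\bar B\cdot\nabla\bar B)=\nabla\{\bar A,\nabla^\perp\bar A\}$ by means of \eqref{final}, \eqref{sheet} and \eqref{r2}. All terms are $\cO(\beta^{1/2})$ except, for $t\le t_1$,
\[
\{\beta\ell|y_2|,\p_{x_1}^2a_{J-1}\}=\dot k_{2J}\,\omega_\sharp(y).
\]
The time integral of its supremum is at most $CQN$. So \eqref{s2} holds with $K=K(J)$.

In \eqref{vel2} we have $|F|\le L^{CJ}$ and $|\nabla F|\le\ell^{-3}$, so $\|F\|_{C^{1/10}}\le\ell^{-1/3}$. Now $\p_t\bar v=\mathbb P(F+E-(\bar\rho-1)\p_t\bar v)$, and $\mathbb P$ is bounded on $L^2\cap C^{1/10}$. Hence $|\bar D_t\bar V|\le\ell^{-1/2}$.

The data are $A_0$ and $e_0(0)$. Each derivative costs at most $L^5/\delta$ on the first and $\ell^{-2}$ on the second, and $|e_0|\le\ell^{J/7}$ by \eqref{size} and \eqref{Ilow}. This proves (P1). Conditions \eqref{s1} and \eqref{s3} now follow.

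The constant $K$ does not depend on $M$, since further corrections are negligible for large $N$. We take $K\ge20J^5$. Proposition \ref{p:stab} then gives an exact solution on $[0,t_3]$, at distance at most $\ell^{100}$ in $H^4$.

\paragraph{End of the proof of Proposition \ref{p:gen}.} We have $\bar\omega=\cO(w)$, with $\|w\|_{L^2(\mathbb B_1)}\le L^C\ell$ and $\|w\|_{L^3(\mathbb B_1)}\le L^C\ell^{2/3}$. Moreover, \eqref{vel2} gives $\|\p_tv\|_{L^2}\le2\|F\|_{L^2}$. This proves the first part of (P2). As long as $d_-\ge\ell^{1/8}$ we have $\sm\le L^4\Gamma^{-J}$, which gives the second part.

Properties (P3) and (P4) follow from the bounds above, Lemma \ref{l:euler} and \eqref{Ubd}.

For (P5), take a product of cut-offs in $x_1/(L^7\delta)$ and in $\log|x_2|$, supported in $\cR_0$, and transport it by $V^*$. Lemma \ref{l:tr} gives $[\vartheta]_1\le e^{C\sqrt N}$, and $D_t\vartheta=(V-V^*)\cdot\nabla\vartheta$.

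For (P6), note that $\sup|\bar\Theta|\ge6Q$ by \eqref{diag}, and that $\nabla^2\bar A(t_2)=\cO(\beta)$ by Lemma \ref{l:geo}. Finally, $\dot k_{2J}=\beta\ell Rk_{2J-1}\ge1$ at some time $t\le t_1$, and $\sup|\p_1^{2J+1}\Psi|\ge L^{-C}\ell$. At that time $\sup|\p_{x_1}^2a_{J-1}|\ge L^{-C}\beta^{-1}$, while the rest of $\Delta\bar A$ is $\cO(\beta^{-1/2})$. \qed

\section{Proof of Theorems \ref{t:odd} and \ref{t:mhd}}\label{s:proof}

Take $N_0\ge N_*(J_0)$ and $S_0=N_0$. Define $(J_{j+1},N_{j+1},S_{j+1})=(J_j',N_j',S_j')$, where $J_j'=J_j+1$ if $J_j^{15}N_j\ge N_*(J_j+1)$, and $J_j'=J_j$ otherwise. Then $N_j\ge N_*(J_j)$, $J_j\to\infty$ and $S_j/N_j\to\infty$. For odd $j$, Section \ref{s:gen} is applied with $x_1$ and $x_2$ exchanged. This reflection is a symmetry of \eqref{E}.

\subsection{Construction of the generations}

The influence of the later generations on generation $j$ is for the moment an unknown. Let $\mathcal Y_j$ be the set of odd functions $f\in C([0,1];L^2(\mathbb B_3))$ such that
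\[
\|f(t)\|_{H^1}\le\ell_j^{20},\qquad\|f(t)-f(t')\|_{L^2}\le\ell_j^{20}|t-t'| .
\]
The product $\mathcal Y=\prod_j\mathcal Y_j$ is convex and compact. Given $(f_j)\in\mathcal Y$, we define successively
\begin{equation}\label{Uj}
U_j^{\rm i}=\nabla^\perp\Big(\chi(|x|)\int f_j\big(x-\Lambda_j^{-1}r_{*j}(x)z\big)\phi(z)\,dz\Big),\qquad U_j^{\rm o}=\sum_{i<j}\phi_{1/L_{i+1}}*v_i ,
\end{equation}
and a solution $(A_j,\eta_j,\omega_j)$ of \eqref{E} in the flow $U_j=U_j^{\rm o}+U_j^{\rm i}$. We put $v_j=\cK\omega_j$ and $V_j=U_j+v_j$. After its final time $t_3^j$, we keep $v_j$ constant. Differentiating the kernels in \eqref{Uj} and using (P2) for $i<j$, we obtain (H1) with fixed constants $K_m$.

\paragraph{The first generation.} Here $A_0=0$, $t_1=t_2=0$ and $t_3=1$, and the vorticity is put directly in the data. As there is no outer flow, we replace $q_0$ in \eqref{q} by $g_1(\zeta+6)$, and add to $\bar\Theta(0)$ the function
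\[
g_1'\big(\tfrac{\xi_1+\xi_2}2+6\big)\,g_1(\zeta+8).
\]
The region $\zeta\ge-6$ is invariant under the model flow, so \eqref{diag} still holds. Let $\omega_0=\eta_0$ solve the Euler equation in the flow $U_0^{\rm i}$, with datum $\omega_\flat$. The proof of Lemma \ref{l:euler} applies, with $q$ in place of $q-q_0$ in \eqref{e2}. It gives the first part of (P2), (P3) and (P4). For (P5) we transport a cut-off supported in $\{|\xi_i|\le12,\ \xi_1+\xi_2\le8\}$. Only these properties will be used for $j=0$.

\begin{lemma}\label{l:ind}
Once generation $j$ is constructed, $U_{j+1}$ is admissible, and $t_2^j<t_2^{j+1}<t_3^{j+1}<t_3^j$. Moreover $d_{j+1}\ge\delta_{j+1}/L_{j+1}$ on $[0,t_2^j]$.
\end{lemma}

\begin{proof}
Drop the index $j$, and use primes for $j+1$. By (H1) and the $H^4$ bound in (P2),
\begin{equation}\label{close}
\|U'-V\|_{C^2}\le\ell^6\qquad\text{on }[0,t_3].
\end{equation}
By (P3), the two integrals in (H2) for $U'$ are at most $J^8N+CQN\le(J')^8N'$ and $\sqrt N+C_J\le\sqrt{N'}$.

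Because the coordinates are exchanged, $q_{U'}=-\p_1U_1'(t,0)$. Let $\bar d'=\delta'$ up to $s=3/Q$, and define it by \eqref{prog} afterwards. For $s\ge3/Q$, (P4) gives
\[
q_{U'}=S(Q-p)+O(S).
\]
Before that time, $\int|q_{U'}|\le J^8N+CN$ by (P3) and (P4). So $\log(d'/\bar d')$ has total variation at most $J^8N+CN\le N'$.

Once $d'$ has reached $(\ell')^{1/2}$ we have $p=0$, so $S'/2\le q_{U'}\le2S'$. The time $t_2'$ corresponds to some $s\in(0,1/2)$, and $N'/S'=(J')^{-7}N/S$. Hence $t_3'<t_3$.
\end{proof}

Thus Proposition \ref{p:gen} provides all the generations $j\ge1$. The times $t_2^j$ and $t_3^j$ converge to a common limit $T\in(0,1]$.

\subsection{The fixed point}

Define $\widetilde f_j=\sum_{i>j}\Delta^{-1}\omega_i$. By (P2) and Poincar\'e's inequality for odd functions, $(\widetilde f_j)\in\mathcal Y$.

The map $(f_j)\mapsto(\widetilde f_j)$ is continuous. Indeed, suppose that a sequence of flows $U_j$ converges in $C([0,1];H^m)$ for all $m$. Then the times $t_k^j$ and the data of generation $j$ converge. The solutions are bounded in $H^4$, equicontinuous in time, and have their vorticity and field in $\mathbb B_1$. Every limit point solves \eqref{E}, so by uniqueness $v_j$ converges in $C([0,1];L^2)$. We conclude by induction on $j$, since the series defining $\widetilde f_j$ converges uniformly.

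By the Schauder--Tychonoff theorem, there is a fixed point. We work with it from now on, and restrict time to $[0,T]$. Let $\Sigma_j(t)$ be the image under the flow of $V_j$ of the support of the data of generation $j$.

\begin{lemma}\label{l:sep}
If $i>j$, $x\in\Sigma_j(t)$ and $x'\in\Sigma_i(t)$, then $|x-x'|\ge2\Lambda_j^{-1}r_{*j}(x)$.
\end{lemma}

\begin{proof}
Parameters without index refer to generation $j$. Let $x'(t)$ be a trajectory of $V_i$ in $\Sigma_i$. By \eqref{Uj}, (P2) and \eqref{close},
\[
|V_i-U_{j+1}^{\rm o}|\le C\ell_{j+1}^{1/2},\qquad|V_i-V_j|\le\ell^5 .
\]
By (H2), (P3) and \eqref{close}, $\int_0^{t_2}\|\wh U^{\rm o}_{j+1}\|_{L^\infty}\le N_{j+1}$. So (P1) gives $|x'|\le L_{j+1}^{10}\delta_{j+1}\le\ell^2$ up to $t_2$. Afterwards, (P4) gives $|\dot x'|\le3S|x'|$ whenever $L\ell\le|x'|\le L^5\ell$, for a time at most $N/S$. Hence $|x'|\le L^5\ell$ on $[0,T]$. This proves the lemma if $|x|\ge2L^5\ell$.

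By (P5), the function $\vartheta$ changes by at most $\beta^{1/4}+\ell^2$ along the trajectories in $\Sigma_i$ and $\Sigma_j$. So $\vartheta(x)-\vartheta(x')\ge1/2$. On $\mathbb B_{2L^5\ell}$ we have $|\nabla\vartheta|\le3L^{86}/\ell$. Therefore $|x-x'|\ge L^{-87}\ell$, which suffices.
\end{proof}

The distance in Lemma \ref{l:sep} also exceeds $2/L_{j+1}$. The stream function of each generation is harmonic outside its support. By the mean value property, the mollifications in \eqref{Uj} have no effect near $\Sigma_j$. Hence
\[
V_j=V:=\sum_{i\ge0}v_i\qquad\text{near }\Sigma_j(t).
\]

\subsection{End of the proof}

Put $A=\sum A_j$. The supports are disjoint, and $A$ is transported by $V$. Equation \eqref{vel2} for generation $j$ now reads
\[
\p_tv_j+\omega_jV^\perp+(\rho_j-1)D_tV+\nabla\widetilde\Pi_j=B_j\cdot\nabla B_j .
\]
By (P2) we can sum over $j$ in $L^2$. We find that $(A,V)$ solves \eqref{M}, with $V$ and $B$ bounded.

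By Lemma \ref{l:ind}, the second part of (P2) applies on $[0,t_2^j]$ to all generations $i>j$. So the series for $V$ and $B$ converge in $W^{1,\infty}\cap L^2$, locally uniformly on $[0,T)$. In particular $B$ and $\nabla B$ vanish at the origin.

By (P1) and $J_j\to\infty$, the functions $A(0)$ and $\curl(\rho V)(0)=\sum\eta_j(0)$ belong to $C_c^\infty$. The $C^{k+1}$ norm of $A(0)$ is as small as we like if $J_0$ and $N_0$ are large. As $V(0)\in L^2$ is divergence-free, elliptic regularity gives $V(0)\in H^\infty$. Its vorticity has compact support.

By the usual $L^2$ estimate for the difference of two solutions, the smooth solution with these data coincides with ours as long as both exist. On compact subintervals of $[0,T)$, the gradients $\nabla V$ and $\nabla B$ are bounded. So is $\nabla\Pi$: it belongs to $L^2$ and solves \eqref{press} with $U=0$, a Lipschitz coefficient and a bounded right-hand side. The continuation criteria recalled in the Introduction show that the solution belongs to $C([0,T);H^\infty)$.

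At time $t_2^j$ we have $\|V-V_j\|_{C^1}\le1$, by (H1) and (P2). So, for $j\ge1$, (P4) and (P6) give
\[
|\nabla V(t_2^j,0)|\ge S_j/4,\qquad\|\curl V(t_2^j)\|_{L^\infty(\Sigma_j)}\ge S_j/N_j,\qquad\sup_{t<T}\|\Delta A\|_{L^\infty}\ge\beta_j^{-1/2}.
\]
All three right-hand sides tend to infinity, and $t_2^j\to T$. For $\kappa=0$ this proves Theorem \ref{t:mhd}.

For $\kappa=1/\nu$, recall that $u=V+B/\sqrt\rho$. Thus $\nabla u(t,0)=\nabla V(t,0)$. By (P6), $\curl u-\curl V$ is bounded on $\Sigma_j(t_2^j)$, uniformly in $j$. Finally, $\Delta\rho=2\kappa\sqrt\rho\,\Delta A+2\kappa^2|B|^2$. This proves Theorem \ref{t:odd}. \qed

\end{document}
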